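\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathbf e}
\newcommand{\p}{\mathbf p}
\newcommand{\T}{\mathbf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Hl}{\mathscr H_{\loc}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-uniqueness for geometric wave equations]{Non-uniqueness for deterministic and stochastic geometric wave equations with values in compact homogeneous spaces}
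\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact Riemannian homogeneous space with $\pi_2(M)\neq0$ (e.g.\ $\mathbb S^2$ or $\mathbb{CP}^n$) and let $d\ge3$. We prove that the wave map equation on $\R^{1+d}$ with values in $M$ has infinitely many global weak solutions for \emph{every} initial datum of locally finite energy, smooth and constant data included. For the stochastic equation, driven by any spatially homogeneous Wiener process with finite spectral measure, we prove that uniqueness in law fails for an open and dense set of data, even among solutions satisfying the local energy inequality. The proofs are topological and do not use convex integration.
\end{abstract}
\maketitle

\section{Introduction}

Wave maps into a compact homogeneous space $M$ exist globally, in the weak sense, for all data of finite energy and in all dimensions. This was proved by Shatah \cite{Sh} for spheres and by Freire \cite{Fr} in general. Brze\'zniak and Ondrej\'at \cite{BO} extended the result to the stochastic equation
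\begin{equation}\label{eq}
\mathbf D_t\partial_tu=\sum_{k=1}^d\mathbf D_{x_k}\partial_{x_k}u+f(u,\partial_tu,\nabla u)+g(u,\partial_tu,\nabla u)\,\dot W,
\qquad (u,\partial_tu)(0)=z_0 .
\end{equation}
They left uniqueness open, see \cite[Remark 4.5]{BO}. We show that, if $d\ge3$ and $\pi_2(M)\ne0$, non-uniqueness is the rule.

Let us recall what is known. For $d=1$ uniqueness holds, see Zhou \cite{Zh1} and, for strong solutions of the stochastic equation, \cite{BO1}. Struwe \cite{St} proved that a smooth wave map is unique among weak solutions satisfying the energy inequality. For $d\ge3$ and $f=g=0$, examples of non-uniqueness based on equivariant self-similar solutions were given by Shatah and Tahvildar-Zadeh \cite{STZ} and by Cazenave, Shatah and Tahvildar-Zadeh \cite{CST}, see also Germain \cite{Ge}. The work closest to ours is that of Widmayer \cite{Wi}. In the spirit of Coron's example \cite{Co} for the heat flow, he showed that the penalization method, started from a suitable non-stationary weakly harmonic map, does not produce the static solution.

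All these examples rely on special data for which a singular solution is known in advance. They do not tell us whether non-uniqueness survives a perturbation of the datum or the addition of noise. Nor do they tell us whether a weak solution of finite energy can branch off a smooth one. Convex integration, which has recently been applied to semilinear wave equations \cite{QZ}, meets an obstacle here: for a homogeneous target, a weak limit of solutions with bounded energy is again a solution.

We prove two theorems. The first says that for $f=g=0$ every datum has infinitely many weak solutions, with an arbitrarily small excess of energy. In particular a wave map of finite energy can emerge from a constant, as in Scheffer's paradox \cite{Sc} for the Euler equations. Related phenomena for weakly harmonic maps were found by Rivi\`ere \cite{Ri} and Ziener \cite{Zi}. The second theorem says that neither the energy inequality nor noise restores uniqueness: for all $f$, $g$ and $W$ considered in \cite{BO}, there is an open and dense set of data having two solutions with different laws, both of which satisfy the local energy inequality.

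\section{Notation and Conventions}

Throughout the paper $d\ge3$, and $M$ is a connected compact Riemannian homogeneous space with $\pi_2(M)\neq0$, embedded in $\R^n$ as in Section \ref{sec:M}.

\begin{trivlist}
\item[$\bullet$] $B(x,R)$ is an open ball in $\R^d$ and $B_R=B(0,R)$. An integral without a domain is taken over $\R^d$.
\item[$\bullet$] $\Hl=H^1_{\loc}(\R^d;\R^n)\oplus L^2_{\loc}(\R^d;\R^n)$. The set $\Hl(M)$ of those $(u,v)\in\Hl$ for which $u\in M$ and $v\in T_uM$ a.e.\ is closed, so it is a complete metric space.
\item[$\bullet$] $\e(u,v)=\frac12|\nabla u|^2+\frac12|v|^2$ and $\e(u)=\e(u,0)$.
\item[$\bullet$] $\zeta_m=m^d\zeta(m\,\cdot)$, where $\zeta$ is a smooth even probability density supported in $B_1$.
\item[$\bullet$] $W$ is a spatially homogeneous Wiener process with finite spectral measure $\mu$. We only use that $W=\sum_l\beta_l\xi_l$, where the $\beta_l$ are independent Brownian motions and the $\xi_l$ are continuous functions such that $\sum_l\xi_l^2$ equals a finite constant $c_\mu$, cf.\ \cite[Section 3]{BO}.
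\item[$\bullet$] As in \cite{BO}, $f(p,v_0,\dots,v_d)=\sum_{k=0}^df_k(p)v_k+f_{d+1}(p)$. Here $f_0$ is a real function on $M$, $f_1,\dots,f_d$ are endomorphisms of $TM$, $f_{d+1}$ is a vector field, and all of them are continuous. The coefficient $g$ has the same form.
\end{trivlist}

\section{The target manifold $M$}\label{sec:M}

By \cite[Section 6]{BO}, $M$ can be embedded isometrically in $\R^n$ so that a group of orthogonal maps acts transitively on it. Moreover, there exist a smooth function $F\ge0$, constant outside a ball and with $F^{-1}(0)=M$, skew-symmetric matrices $A^1,\dots,A^N$ and smooth vector fields $Y^1,\dots,Y^N$ on $M$ such that
\begin{equation}\label{sym}
\lb\nabla F(y),A^iy\rb=0,\qquad A^ip\in T_pM,\qquad v=\sum_i\lb v,A^ip\rb Y^i(p)
\end{equation}
for $y\in\R^n$, $p\in M$ and $v\in T_pM$. We denote by $\Pi$ the nearest point projection onto $M$.

We will use three classical facts. In them $\Sigma$ is a bi-Lipschitz image of $\mathbb S^2$.
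\begin{itemize}
\item[\textbf{T1}] Lipschitz maps are dense in $H^1(\Sigma;M)$, and the free homotopy class extends to a locally constant function on $H^1(\Sigma;M)$, see \cite{SU,BN}. A map is called \emph{essential} if its class is not trivial.
\item[\textbf{T2}] There is a smooth essential map $\phi:\mathbb S^2\to M$ whose energy $E_*=\frac12\int_{\mathbb S^2}|d\phi|^2>0$ equals the least area of an essential map, see \cite{SaU,MY}. Hence every essential $w\in H^1(\Sigma;M)$ has area, and a fortiori energy, at least $E_*$.
\item[\textbf{T3}] Three discs of class $H^1$ in $M$ with a common boundary loop of class $H^1$ form three spheres. If two of these spheres are inessential, so is the third. (Approximate the discs by continuous ones with the same boundary.)
\end{itemize}

\begin{definition}
Let $B$ be a ball and $w,w'\in H^1(B;M)$. We write $w\approx w'$ on $B$ if $w$ and $w'$ are joined by a path of $M$-valued maps which belongs to $H^1((0,1);H^1(B;\R^n))$.
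\end{definition}

\begin{remark}\label{rem:pin}
We will restrict maps to families of two-spheres lying in parallel three-dimensional planes. In each plane, the spheres are either round and concentric, or are made of pieces of level sets of two distance functions which meet along a circle. By the Fubini theorem and the coarea formula, a path as above restricts to a continuous path in $H^1(\Sigma;M)$ for almost every sphere $\Sigma\subset B$ of the family. By \textbf{T1}, if $w\approx w'$, then $w|_\Sigma$ and $w'|_\Sigma$ are homotopic for almost every $\Sigma$.
\end{remark}

The next lemma is a standard consequence of the Luckhaus interpolation lemma, see \cite{Lu} and \cite[Section 2.7]{Si}.

\begin{lemma}\label{lem:flat}
If $u\in H^1(B_1;M)$ and $\int_{B_1}\e(u)$ is small enough, then there is $\tilde u\in H^1(B_1;M)$ which has the same trace, is constant on $B_{1/2}$ and satisfies $\int_{B_1}\e(\tilde u)\le C\int_{B_1}\e(u)$.
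\end{lemma}

After scaling, it applies on all sufficiently small balls centred at a Lebesgue point of $\e(u)$.

\section{The main results}

A \emph{weak solution} of \eqref{eq} is understood as in \cite[Definition 4.3]{BO}. It consists of a stochastic basis, a Wiener process $W$ and an adapted weakly continuous $\Hl(M)$-valued process $z=(u,v)$ such that $z(0)=z_0$, $\partial_tu=v$ and
\[
dv=\Big[\Delta u+\mathbf S_u(v,v)-\sum_k\mathbf S_u(\partial_ku,\partial_ku)+f\Big]dt+g\,dW
\]
when tested against functions in $C_c^\infty(\R^d)$. Here $\mathbf S$ is the second fundamental form of $M$. By \cite[Proposition 7.1]{BO}, the last equation is equivalent to the balance laws
\begin{equation}\label{noether}
d\!\int\!\varphi\lb v,A^iu\rb=\int\Big[\varphi\lb f,A^iu\rb-\sum_k\partial_k\varphi\,\lb\partial_ku,A^iu\rb\Big]dt+\int\!\varphi\lb g,A^iu\rb\,dW
\end{equation}
for all $i$ and all $\varphi\in C_c^\infty(\R^d)$.

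\begin{theorem}\label{thm1}
Let $f=g=0$, $z_0\in\Hl(M)$ and $\gamma>0$. Then \eqref{eq} has infinitely many non-random weak solutions on $\R_+\times\R^d$. They are pairwise different on the time interval $[0,\gamma]$ and, for some constant $C$, they satisfy
\begin{equation}\label{almost}
\int_{B(x,R-t)}\e(z(t))\le\int_{B(x,R)}\e(z_0)+\min\{\gamma,Ct^{d-2}\},\qquad x\in\R^d,\quad 0\le t<R .
\end{equation}
\end{theorem}

\begin{remark}
If $z_0$ has finite energy, then the energy of these solutions exceeds the initial one by at most $\gamma$. By \eqref{almost} the datum is attained strongly. In view of \cite{St}, the last term of \eqref{almost} cannot be omitted for smooth data.
\end{remark}

The second result concerns solutions which do not create energy.

\begin{definition}
A weak solution is \emph{admissible} if, for all $x\in\R^d$ and $0\le t<R$,
\begin{equation}\label{adm}
\E\int_{B(x,R-t)}\e(z(t))\le e^{C_0t}\Big(\int_{B(x,R)}\e(z_0)+C_0t\,|B_R|\Big).
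\end{equation}
Here $C_0$ is the constant in \eqref{loc} below. It depends only on $c_\mu$ and on the supremum norms of the $f_k$ and $g_k$, and $C_0=0$ if $f=g=0$.
\end{definition}

\begin{theorem}\label{thm2}
There are open and dense sets $\mathscr O_1\supset\mathscr O_2\supset\dots$ in $\Hl(M)$ such that the following holds for all $f$, $g$ and $\mu$.
\begin{itemize}
\item[(i)] There is $j$ such that every $z_0\in\mathscr O_j$ has two admissible weak solutions for which the laws of $u$ on $C(\R_+;L^2_{\loc})$ are different.
\item[(ii)] Every $z_0$ in the residual set $\bigcap_j\mathscr O_j$ has two admissible weak solutions for which the laws of $u$ on $C([0,t];L^2_{\loc})$ are mutually singular for every $t>0$.
\end{itemize}
If $f=g=0$, the two solutions are non-random.
\end{theorem}

\begin{remark}
The theorems apply to $\mathbb S^2$, $\mathbb{RP}^2$, complex projective spaces, complex Grassmannians and flag manifolds. Since great two-spheres are totally geodesic, Theorem \ref{thm1} also gives non-constant wave maps into $\mathbb S^n$, $n\ge3$, with constant data. We do not know whether either theorem holds in full for these spheres. Nor do we know whether Theorem \ref{thm1} holds when $g\ne0$. Its proof selects a parameter by looking at the future, and this would destroy adaptedness.
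\end{remark}

\section{Outline of the proofs}

A viscous term, like the one used for existence in \cite{Zh2,MS}, makes the velocity belong to $H^1$. By Remark \ref{rem:pin} it pins the topological singularities of the map. For the heat flow, relaxed energies were used to a similar effect in \cite{BCGS}. The pinning disappears from \eqref{noether} as the viscosity tends to zero, but it leaves behind lower bounds for the energy. They are obtained by slicing, as in Brezis, Coron and Lieb \cite{BCL}.

For Theorem \ref{thm2} we insert into the datum a small copy of an unbalanced harmonic cone. The lower bounds keep the viscous limit close to the cone. The limit of the purely penalized equation has to move, by the mechanism of \cite{Co,Wi}. We show that both conclusions are stable in the energy space and under noise.

For Theorem \ref{thm1} we create two parallel dipoles out of a point and pull their singularities apart. The difficulty is that the energy of a dipole may concentrate on a set of codimension two and leave no trace in the weak limit. Short dipoles do prefer this concentrated state. Long ones can lower their energy by spreading. By the intermediate value theorem we find a length for which the dipoles, at a prescribed time, have neither concentrated nor reconnected. A monotonicity formula supplies the sharp energy bound that this argument requires.

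\section{Preparation for the proofs}

\subsection{The approximate problem}
Let $\vartheta_m\in C_c^\infty(\R^d;[0,1])$ equal $1$ on $B_m$, and let $\tau_m$ be the radial retraction of $\R^n$ onto the ball of radius $m$. Extend the $f_k$ to continuous compactly supported functions on $\R^n$, with $f_0$ scalar. Approximate them uniformly by smooth functions $f_k^m$ supported in a fixed ball, and put
\[
f^m=\vartheta_m\Big[f_0^m(U)\tau_m(V)+\sum_{k=1}^df_k^m(U)\tau_m(\partial_kU)+f^m_{d+1}(U)\Big].
\]
Define $g^m$ in the same way. We consider the system
\begin{equation}\label{app}
\partial_tU=V,\qquad dV=\big[\Delta U-k_m(t)\nabla F(U)+H+f^m\big]dt+g^m\,dW .
\end{equation}
Here $k_m\ge m$ is a non-increasing Lipschitz function. The term $H$, to be specified later, is a bounded linear function of $(V,\nabla U)\in L^2$ with values in $L^2$. An initial datum $(u_0,v_0)\in\Hl(M)$ is always replaced by $(p_0+\vartheta_m(u_0-p_0),\vartheta_mv_0)$, where $p_0\in M$ is fixed. Local estimates are stated for $m$ so large that this cut-off is not seen.

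The coefficients of \eqref{app} are globally Lipschitz in $(U-p_0,V)\in H^1\oplus L^2$. Thus there is a unique global solution with continuous paths in this space, and it depends continuously on the datum. For a solution of \eqref{app} we put
\[
\e=\e(U,V)+k_mF(U),\qquad \p_i=\lb V,\partial_iU\rb,\qquad \T_{ij}=\lb\partial_iU,\partial_jU\rb+(|V|^2-\e)\delta_{ij}.
\]
Note that $|\p|\le\e$. A subscript $r$ will denote a radial component.

\begin{lemma}
Let $a(t,x)\in\R$ and $b(t,x)\in\R^d$ be Lipschitz with bounded support. Then
\begin{equation}\label{bal}
\begin{split}
d\int(a\e+b\cdot\p)={}&\int\big[\partial_ta\,\e+(\partial_tb-\nabla a)\cdot\p-\nabla b:\T+ak_m'F(U)\big]dt\\
&+\int\lb aV+b\cdot\nabla U,(H+f^m)\,dt+g^m\,dW\rb+\frac{c_\mu}2\int a|g^m|^2dt .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
View \eqref{app} as a linear wave equation whose drift and diffusion take values in $L^2$. Mollify it in $x$, apply the It\^o formula to the quadratic part of $a\e+b\cdot\p$ and integrate by parts. Only first derivatives of $U$ remain, so the mollification can be removed. The terms containing $F$ follow from the chain rule.
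\end{proof}

\subsection{Tightness and identification of the limit}
The following is a variant of the argument in \cite[Sections 9 and 10]{BO}.

\begin{proposition}\label{prop:comp}
Let $(U_j,V_j)$ solve \eqref{app} with $m=m_j\to\infty$, $H=H_j$ and non-random data converging in $\Hl$ to $z_0\in\Hl(M)$. Put $K_j(R)=\sup_{t\le R}\int_{B_R}\e$. Assume that for all $R$, $i$ and $\varphi\in C_c^\infty(\R^d)$
\begin{equation}\label{comp}
\sup_j\E K_j(R)<\infty,\qquad \E\int_0^R\Big|\int\varphi\lb H_j,A^iU_j\rb\Big|\,dt\to0 .
\end{equation}
Then there is a weak solution $z=(u,v)$ of \eqref{eq} such that, along a subsequence, $U_j\to u$ in law in $C(\R_+;L^2_{\loc})$. For every $t$ and every non-negative $\psi\in C_c(\R^d)$,
\[
\E\int\psi\,\e(z(t))\le\liminf_j\E\int\psi\,\e(U_j(t),V_j(t)).
\]
If $f=g=0$, then $z$ is non-random.
\end{proposition}

\begin{proof}
Let $N_j^i=\lb V_j,A^iU_j\rb$. By \eqref{sym} and the skew-symmetry of $A^i$, the process $\int\varphi N^i_j$ satisfies \eqref{noether} with $f^m$, $g^m$ and the additional drift $\int\varphi\lb H_j,A^iU_j\rb$. This drift is negligible by \eqref{comp}. The remaining drift and the rate of the quadratic variation are bounded in terms of the $K_j(R)$. Hence these processes are tight in $C(\R_+)$. By the Rellich and Arzel\`a--Ascoli theorems, the $U_j$ are tight in $C(\R_+;L^2_{\loc})$.

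Apply the Skorokhod theorem jointly to the $U_j$, the above processes with $\varphi$ in a countable dense set, the $\beta_l$, and the numbers $K_j(R)$, $R\in\mathbb N$. We may then assume that all of them converge almost surely. The limit $u$ of the $U_j$ takes values in $M$, and $U_j(t)\rightharpoonup u(t)$ in $H^1_{\loc}$ for every $t$.

If $\bar v$ is a weak limit point of $V_j(t)$ in $L^2_{\loc}$, then the distributional limit $N^i(t)$ of $N_j^i(t)$ equals $\lb\bar v,A^iu(t)\rb$. So the tangential part of $\bar v$ is $v(t)=\sum_iN^i(t)Y^i(u(t))$, whichever limit point we take. The process $z=(u,v)$ is weakly continuous and satisfies the asserted inequality. The field $\partial_tu$ is tangent and $\lb\partial_tu,A^iu\rb=N^i$ a.e., so $\partial_tu=v$.

Since $f_0$ is scalar and $|\tau_m(y)-y|\le|y|^2/m$, for every $t$ we have
\[
\lb f^m,A^iU_j\rb\rightharpoonup\lb f(u,v,\nabla u),A^iu\rb\quad\text{in }L^2_{\loc},
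\]
with bounds locally uniform in $t$. The same holds for $g$. As $\sum_l\|\varphi\xi_l\|_{L^2}^2<\infty$, the integrands $\big(\int\varphi\xi_l\lb g^m,A^iU_j\rb\big)_l$ converge strongly in $L^2(0,R;\ell^2)$, almost surely. The limiting $\beta_l$ are Brownian motions for the filtration generated by them and $z$, because independence of the increments from the past passes to the limit. Therefore the stochastic integrals converge in probability, see \cite[Lemma 2.1]{DGT}, and $z$ satisfies \eqref{noether}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\subsection{The sets $\mathscr O_j$}
Write $x=(x',x'')\in\R^3\times\R^{d-3}$. Composing $\phi$ with a M\"obius map which concentrates the energy near a point, we obtain an essential map $\phi_*$ of energy $E_*$ such that
\begin{equation}\label{unbal}
\int_{\mathbb S^2}\omega_1|d\phi_*(\omega)|^2\,d\omega>0 .
\end{equation}
Let $u_*(x)=\phi_*(x'/|x'|)$. We say that $z_0=(u_0,v_0)$ has a \emph{$\delta$-cone} at $(x_0,s)$ if $|x_0|<1$, $0<s<\delta$ and
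\[
\|u_0(x_0+s\,\cdot)-u_*\|_{H^1(B_4)}+\|sv_0(x_0+s\,\cdot)\|_{L^2(B_4)}<\delta .
\]
Let $\mathscr O_j$ be the set of data which have a $1/j$-cone. It is clearly open.

To see that it is dense, choose a smooth map $h:\R^d\to\R^3$ which equals $x'$ on $B_4$, equals a non-zero constant outside $B_6$, and has $0$ as a regular value. Then $\phi_*(h/|h|)\in H^1_{\loc}$, because $|h|^{-1}\in L^2_{\loc}$. Using a geodesic on $B_7\setminus B_6$, we can make this map equal to any given $q\in M$ outside $B_7$, with energy bounded independently of $q$. Now let $x_0\in B_1$ be a Lebesgue point of $\e(z_0)$ and let $s$ be small. Apply Lemma \ref{lem:flat} on $B(x_0,14s)$, set $v_0=0$ on this ball, and insert the above map, scaled by $s$, into $B(x_0,7s)$. The new datum has an exact cone at $(x_0,s)$. Its energy on $B(x_0,14s)$ is $O(s^{d-2})$, so it tends to $z_0$ as $s\to0$.

\subsection{Two approximations}
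Fix $\kappa\in C_c^\infty(B_6)$ with $\kappa=1$ on $B_5$. For $\eps\in[0,1]$ let $U_{m,\eps}$ solve \eqref{app} with the datum $z_0$ and
\[
k_m=m,\qquad H=-\eps J^*JV,\qquad Jw=\kappa\nabla(\zeta_m*w).
\]
We use \eqref{bal} with $b=0$ and $a=\rho=\chi(|x-x_1|+t)$, where $\chi\ge0$ is Lipschitz, non-increasing and eventually zero. Then $\partial_t\rho\,\e-\nabla\rho\cdot\p=-|\partial_t\rho|(\e-\p_r)\le0$.

First let $\rho=1$ on $[0,R]\times B_R$, where $R\ge7$. Then $\int\rho\lb V,H\rb=-\eps\|JV\|_{L^2}^2$. The Burkholder and Gronwall inequalities give, uniformly in $m$ and $\eps$,
\begin{equation}\label{apriori}
\E\sup_{t\le R}\int_{B_R}\e+\eps\,\E\int_0^R\|JV\|_{L^2}^2\,dt\le C_R .
\end{equation}
For a general $\rho$, the Friedrichs lemma gives $\|J(\rho V)-\rho JV\|_{L^2}\le C_\rho\|V\|_{L^2(B_7)}$. Together with \eqref{apriori} this yields
\begin{equation}\label{loc}
\begin{split}
\E\int\rho(t)\e(t)&+\E\int_0^t\!\!\int|\partial_t\rho|(\e-\p_r)\\
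&\le\int\rho(0)\e(z_0)+C_0\,\E\int_0^t\!\!\int\rho\,(\e+1)+C_\rho\sqrt\eps .
\end{split}
\end{equation}
Finally, $|\int\varphi\lb H,A^iU\rb|\le C\eps\|JV\|_{L^2}\|\varphi U\|_{H^1}$, so the second quantity in \eqref{comp} is $O(\sqrt\eps)$. Thus Proposition \ref{prop:comp} applies whenever $m_j\to\infty$ and $\eps_j\to0$. By \eqref{loc} and the Gronwall inequality, every limit is admissible.

Suppose that $z_0$ has a $\delta$-cone at $(x_0,s)$, $\delta\le1$, and put
\[
D(U)=\|U(s\,\cdot,x_0+s\,\cdot)-u_*\|_{L^2((0,1)\times B_1)} .
\]
In the next two proofs we work in these rescaled variables. The drift $f^m$ and the diffusion $g^m$ are then bounded by $Cs(1+\sqrt\e)$ and $Cs^{1/2}(1+\sqrt\e)$ respectively, and $c_\mu$ is unchanged. We write $o_\delta(1)$ for a bound which tends to $0$ with $\delta$ and does not depend on $z_0$, $x_0$ or $s$.

\begin{lemma}\label{lem:free}
There is $\eta_0>0$, depending only on $u_*$, such that
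\[
\limsup_{m\to\infty}\PP\{D(U_{m,0})<\eta_0\}\le o_\delta(1).
\]
\end{lemma}

\begin{proof}
Let $\mathcal C=\{t>0,\ |x|+2t<1\}$ and $b=\psi_1(t)\psi_2(|x|)(1,0,\dots,0)$. Here $\psi_1,\psi_2\ge0$ are smooth and not identically zero, $\psi_1$ is supported in $(0,\frac14)$, and $\psi_2$ is non-increasing, constant near $0$ and zero on $[\frac12,\infty)$. Put
\[
\mathcal A(U)=\int_{\mathcal C}(2\e-\p_r),\qquad\mathcal B(U)=\int_{\mathcal C}(\partial_tb\cdot\p-\nabla b:\T).
\]
Since $\partial_tu_*=\partial_ru_*=0$, we have $\mathcal A(u_*)=\int(1-|x|)_+\e(u_*)$ and, by \eqref{unbal},
\[
\mathcal B(u_*)=\int_{\mathcal C}\psi_1\psi_2'\,\frac{x_1}{|x|}\,\e(u_*)<0 .
\]

We claim that, for some $\eta_0>0$, no $U\in H^1(\mathcal C)$ satisfies
\begin{equation}\label{three}
\|U-u_*\|_{L^2(\mathcal C)}<\eta_0,\qquad\mathcal A(U)\le\mathcal A(u_*)+\eta_0,\qquad|\mathcal B(U)|\le\eta_0,
\end{equation}
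whatever the coefficient of $F$ in $\e$. Indeed, $2\e-\p_r$ is the sum of a positive definite quadratic form in $(\partial_tU,\nabla U)$ and twice the potential. A sequence satisfying \eqref{three} with $\eta_0\to0$ would therefore converge to $u_*$ strongly in $H^1(\mathcal C)$, and its potentials would tend to zero in $L^1(\mathcal C)$. This would give $\mathcal B(u_*)=0$.

Now use \eqref{bal} with the multipliers $((1-|x|-2t)_+,0)$ and $(0,b)$. Since $H=0$ and the initial energy on $B_4$ is bounded, so is $\E\sup_{t\le1}\int_{B_1}\e$. Hence the terms containing $f^m$ and $g^m$ are $O(s^{1/2})$ in $L^1(\Omega)$, and
\[
\E|\mathcal A(U_{m,0})-\mathcal A(u_*)|+\E|\mathcal B(U_{m,0})|\le C\delta^{1/2}.
\]
The claim and the Chebyshev inequality complete the proof.
\end{proof}

\begin{lemma}\label{lem:pinned}
$\limsup_{\eps\searrow0}\limsup_{m\to\infty}\E\,D(U_{m,\eps})^2\le o_\delta(1)$.
\end{lemma}

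\begin{proof}
Consider the two-spheres in $B_4$ on which $|x'|$ and $x''$ are constant. Let $\sigma(U)$ be half the squared norm of the gradient of $U$ along them, so that
\[
\e\ge\tfrac12|V|^2+\sigma(U),\qquad\e-\p_r\ge\sigma(U).
\]
Let $G$ be the union of the spheres on which $u_0$ is essential. The integral of $\e(u_*)$ over each sphere is $E_*$. By \textbf{T1} and the Chebyshev inequality, $\int_{B_4\setminus G}\e(u_*)\le o_\delta(1)$.

We claim that for fixed $\eps>0$, $t\le1$ and a bounded radial $\psi\ge0$ supported in $B_4$,
\begin{equation}\label{low}
\liminf_{m\to\infty}\E\int\psi\,\sigma(U_{m,\eps}(t))\ge\int_G\psi\,\e(u_*).
\end{equation}
Otherwise, along a subsequence, the integral on the left falls short of the right-hand side by a fixed amount, with probability bounded from below. By \eqref{apriori} we can choose sample paths with this property for which, in addition, the local energy and $\int\|JV\|^2_{L^2}dt$ are bounded. A subsequence of them converges weakly to an $M$-valued map $u$ with $\partial_tu\in L^2((0,1);H^1(B_4))$. Then $u(t)\approx u_0$ on $B_4$, and Remark \ref{rem:pin} and \textbf{T2} give $\int\psi\sigma(u(t))\ge\int_G\psi\e(u_*)$. This contradicts weak lower semicontinuity.

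Take $\rho=\chi(|x|+t)$ with $\chi=1$ on $(-\infty,2]$ and $\chi=0$ on $[3,\infty)$. By the rescaled form of \eqref{loc}, for $t\le1$,
\[
\E\int\rho(t)\big(\tfrac12|V|^2+\sigma\big)+\E\int_0^t\!\!\int|\partial_t\rho|\,\sigma\le\int\rho(0)\e(u_*)+C\delta+C'\sqrt\eps ,
\]
where $C'$ does not depend on $m$ or $\eps$. By \eqref{low} and the Fatou lemma, the lower limit of the sum of the two terms containing $\sigma$ is at least
\[
\int_G\Big(\rho(t)+\int_0^t|\partial_t\rho|\Big)\e(u_*)=\int_G\rho(0)\e(u_*).
\]
Hence $\limsup_m\E\int_{B_1}|V(t)|^2\le o_\delta(1)+2C'\sqrt\eps$. It remains to integrate $\partial_tU=V$.
\end{proof}

\subsection{Conclusion}
Let $z_0$ have one or countably many cones. Let $u^{\mathrm I}$ be a limit of the $U_{m,0}$. Let $u^{\mathrm{II}}$ be a limit of $U_{m_l,1/l}$, where $m_l$ is so large that, for the first $l$ cones, $\E D^2$ exceeds its upper limit in $m$ by at most $1/l$. Both solutions are admissible. As $D$ is continuous on $C(\R_+;L^2_{\loc})$, Lemmas \ref{lem:free} and \ref{lem:pinned} show that for each of the given $\delta$-cones
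\[
\PP\{D(u^{\mathrm I})<\eta_0\}+\PP\{D(u^{\mathrm{II}})\ge\eta_0\}\le o_\delta(1).
\]
If the right-hand side is less than $1$, the laws are different. This proves (i).

If $z_0\in\bigcap_j\mathscr O_j$, choose $\delta_l$-cones with $\delta_l\to0$ so fast that these bounds are summable, and let $D_l$ be the corresponding functionals. By the Borel--Cantelli lemma, the event that $D_l\ge\eta_0$ for all large $l$ has probability one for $u^{\mathrm I}$ and zero for $u^{\mathrm{II}}$. For every $t>0$ it depends only on the path on $[0,t]$. This proves (ii).\qed

\section{A pair of dipoles}\label{sec:dip}

This section contains the static part of the proof of Theorem \ref{thm1}. Put $\nu=d-2$ and write $y=(y',y'')\in\R^2\times\R^\nu$. For $L\ge\frac18$ let
\[
Q_L=(-L,L)^\nu,\qquad\Gamma_L=\{(1,0),(-1,0)\}\times\overline Q_L,\qquad E_L=2(2L)^\nu E_*,
\]
\[
\chi_L=\min\{1,(4\dist(\cdot,\Gamma_L)-1)_+\}.
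\]
Thus $E_L$ is the energy of two dipoles concentrated on $\Gamma_L$, and $\int\chi_L\e$ measures the energy away from $\Gamma_L$.

\subsection{The initial maps}
We glue $\phi$ to its mirror image. The resulting gain of energy is of the type used by Brezis and Coron \cite{BC}. By stereographic projection from a point where $d\phi\ne0$, regard $\phi$ as a map on $\R^2$, and let $p=\phi(\infty)$. For large $|y'|$ we have $|\phi-p|\le C|y'|^{-1}$, and $|\nabla\phi|$ is comparable to $|y'|^{-2}$. Let $\vartheta$ be a smooth function on $\R^2$ which equals $1$ for $|y'|\le1$ and $0$ for $|y'|\ge2$. For small $\varrho>0$ put
\[
\phi_\varrho(y')=\Pi\big(p+\vartheta(y'/R_0)(\phi(y'/\varrho)-p)\big),\qquad\Phi_\varrho(y_1,y_2)=\phi_\varrho(|y_1|-1,y_2),
\]
and let $\Phi_0=p$. The half-plane $\{y_1<-1\}$, which is discarded, carries at least $c\varrho^2$ of the energy of $\phi(\cdot/\varrho)$. The cut-off costs at most $C\varrho^2R_0^{-2}$. Fixing $R_0$ large, we obtain
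\[
\int_{\R^2}\e(\Phi_\varrho)\le2E_*-c\varrho^2,\qquad\int_{\R^2}|\partial_\varrho\Phi_\varrho|^2\le C\log(1/\varrho).
\]
The second bound holds because $|\partial_\varrho\phi_\varrho|\le C(\varrho+|y'|)^{-1}\mathbf 1_{\{|y'|\le2R_0\}}$. For small $\varrho_0$ define
\[
w_L(y)=\Phi_{\varrho(y'')}(y'),\qquad\varrho(y'')=\varrho_0(1-|y''|_\infty/L)_+ .
\]
Then $w_L-p\in H^1(\R^d)$ has compact support and depends continuously on $L$, and
\begin{equation}\label{seed}
\int\e(w_L)\le E_L+\varrho_0^2L^\nu\big(CL^{-2}\log(1/\varrho_0)-c\big),
\end{equation}
with constants $c,C>0$ independent of $\varrho_0$ and $L$.

Let $\ell\subset\R^\nu$ be a line which is parallel to a coordinate axis and meets $Q_L$. The three-dimensional plane $P_\ell=\R^2\times\ell$ meets $\Gamma_L$ in two segments. On $P_\ell$ the map $w_L$ is continuous away from their four endpoints. It is essential on the boundary of a convex body if one endpoint lies in the interior of the body and the other three lie outside it. Indeed, such a boundary can be deformed to that of a very short cylinder of radius $\frac12$ around the endpoint. On one base of the cylinder $w_L$ is a concentrated copy of $\phi$ or of its mirror image, and on the rest of the boundary it is uniformly close to $p$.

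\subsection{A lower bound for maps close to a constant}

\begin{lemma}\label{lem:trap}
There is $c_1=c_1(d,M)\in(0,1)$ with the following property. Let $L_1\ge1$ and $\theta=c_1L_1^{-2d}$, and let $B$ be a ball containing the unit neighbourhood of $\Gamma_{L_1}$. Suppose that $L\in[\frac18,L_1]$ and $u\approx w_L$ on $B$.
\begin{itemize}
\item[(a)] If $L=\frac18$, then $\int_B(1-\chi_L)\e(u)\ge E_L$.
\item[(b)] For all $K,\eta>0$ there is $\eta'>0$, independent of $u$ and $L$, such that if
\[
\int_B\e(u)\le K,\qquad\int_B\chi_L\e(u)\le\theta,\qquad\inf_{q\in M}\|u-q\|_{L^2(B)}\le\eta',
\]
then $\int_B(1-\theta\chi_L)\e(u)\ge E_L-\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In almost every plane $P_\ell$ of a fixed direction, consider the spheres of radii less than $2L=\frac14$ around one endpoint of each segment. They lie in $\{\chi_L=0\}$, and $u$ is essential on almost all of them by Remark \ref{rem:pin}. Apply \textbf{T2} and integrate.

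(b) We write $o(1)$ for quantities which tend to $0$ with $\eta'$, uniformly in $u$ and $L$. Let $q$ attain the infimum and put
\[
I=\int_B\chi_L\e(u),\qquad h=|u-q|^2/\eta'+\eta'|\nabla u|^2 .
\]
Then $\int_Bh\le(1+2K)\eta'$. Call a line $\ell$ as above \emph{good} if
\[
\int_{P_\ell\cap B}\chi_L\e(u)\le E_*/8,\qquad\int_{P_\ell\cap B}h\le\sqrt{\eta'} .
\]
Null sets of lines and surfaces will be disregarded.

\emph{Step 1: surfaces crossing a segment.} Fix a good line and one of the two segments in $P_\ell$, with endpoints $P^\pm$. Let $N_c$ be its $c$-neighbourhood in $P_\ell$. For $c\in(\frac12,1)$ we have $\chi_L=1$ on $\partial N_c$. So we can choose such a $c$ with
\[
\int_{\partial N_c}\e(u)\le E_*/2,\qquad\int_{\partial N_c}h=o(1).
\]
The cylindrical part of $\partial N_c$ is a union of circles $C_\tau$ of radius $c$, at heights $\tau\in(-L,L)$. For $\tau$ outside a set of measure $o(1)$,
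\[
\|u-q\|^2_{L^\infty(C_\tau)}+\|u-q\|^2_{H^{1/2}(C_\tau)}\le C\int_{C_\tau}h=o(1).
\]
Projecting the harmonic extension of $u|_{C_\tau}$ onto $M$, we get a disc $\Delta_\tau$ in $M$ which has this boundary and area $o(1)$. The circle $C_\tau$ divides $\partial N_c$ into two caps. By \textbf{T2}, the restriction of $u$ to either cap forms with $\Delta_\tau$ an inessential sphere.

Let $S\subset N_c$ be either the flat disc bounded by $C_\tau$, or the part in $N_c$ of a sphere through $C_\tau$ with centre $P^+$ or $P^-$ and radius less than $2L$. Then $S$ and one of the caps bound a convex body containing exactly one endpoint. By Remark \ref{rem:pin}, $u$ is essential on the boundary of this body. By \textbf{T3}, $u|_S$ forms with $\Delta_\tau$ an essential sphere. Therefore
\begin{equation}\label{disc}
\int_S\e(u)\ge E_*-o(1).
\end{equation}
The same bound holds on the full spheres around $P^\pm$ of radii less than $\min\{c,2L\}$.

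\emph{Step 2: two consequences.} The neighbourhoods of the two segments are disjoint. Thus \eqref{disc} for flat discs gives
\begin{equation}\label{planar}
\int_{(\R^2\times\{y''\})\cap B}\e(u)\ge2E_*-o(1)
\end{equation}
for all $y''\in\ell\cap Q_L$ outside a set of length $o(1)$.

The radius of the sphere through $C_\tau$ is a $1$-Lipschitz function of $\tau$. So the exceptional radii in \eqref{disc} have measure $o(1)$, and integration over the radii gives
\[
\int_{N_c}\Psi\,\e(u)\ge2LE_*-o(1),\qquad\Psi(y)=\sum_\pm\Big(1-\frac{|y-P^\pm|}{2L}\Big)_+ .
\]
By the triangle inequality $\Psi\le1$. If $y$ is at distance at least $\frac14$ from the segment, then $|y-P^+|+|y-P^-|\ge2L+c'/L_1$ with an absolute constant $c'>0$. It follows that $\Psi\le1-\theta_1\chi_L$, where $\theta_1=c''L_1^{-2}\le1$ and $c''>0$ is absolute. Adding the contributions of both segments and of the rest of $P_\ell\cap B$, we get for every good line
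\begin{equation}\label{slice}
\int_{P_\ell\cap B}(1-\theta_1\chi_L)\e(u)\ge4LE_*-o(1).
\end{equation}
If $\nu=1$ there is only one line. It is good when $c_1$ and $\eta'$ are small, and (b) follows.

\emph{Step 3: the case $\nu\ge2$.} In each coordinate direction, the lines which are not good form a set of $(\nu-1)$-dimensional measure at most $CI+o(1)$. Let $Z$ be the set of points of $Q_L$ which lie on no good line. The Loomis--Whitney inequality \cite{LW} bounds $|Z|^{\nu-1}$ by the product of the measures of the $\nu$ coordinate projections of $Z$. Hence
\[
|Z|\le CI^{\nu/(\nu-1)}+o(1).
\]
Moreover, \eqref{planar} holds on $Q_L\setminus Z$ outside a set of measure $o(1)$.

Let $G_i\subset Q_L$ be the set covered by the good lines of direction $i$, and let $X_i=G_i\cup Z\cup(\R^\nu\setminus Q_L)$. Using \eqref{slice} over $G_i$ and \eqref{planar} over $Q_L\setminus(G_i\cup Z)$, we find
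\[
\int_B\e(u)\ge E_L-2E_*|Z|+\theta_1\int_{B\cap\{y''\in X_i\}}\chi_L\e(u)-o(1).
\]
The sets $X_i$ cover $\R^\nu$. Averaging over $i$ gives
\[
\int_B\e(u)\ge E_L+\frac{\theta_1}\nu I-CI^{\nu/(\nu-1)}-o(1),
\]
where $C=C(d,M)$. For $I\le\theta$ and $c_1$ small, the right-hand side is at least $E_L+\theta I-o(1)$.
\end{proof}

\subsection{Choice of constants}
Take $L_1=\log(1/\varrho_0)$. Then $\theta$ is a negative power of $\log(1/\varrho_0)$, up to a constant. By \eqref{seed} we can fix $\varrho_0$ so small, and then $\eta\in(0,1)$ so small, that
\begin{equation}\label{gap}
\int\e(w_L)+2\eta<E_L+\theta^2\quad\text{for }L\in[\tfrac18,L_1],\qquad\int\e(w_{L_1})+2\eta<E_{L_1}.
\end{equation}
Let $B=B_\Lambda$ be as in Lemma \ref{lem:trap} and contain the supports of all $w_L-p$, $L\le L_1$. Put $K=1+\sup_{L}\int\e(w_L)$, and let $\eta'$ be given by Lemma \ref{lem:trap}(b). None of these constants changes if $w_L$ is composed with an isometry of $M$. Hence $p$ may be any point of $M$.

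\section{Proof of Theorem \ref{thm1}}

After a translation, we may assume that $0$ is a Lebesgue point of $\e(z_0)$. Then
\begin{equation}\label{leb}
\int_{B_s}\e(z_0)\le Cs^d,\qquad s\le4 .
\end{equation}

\subsection{Expanding dipoles}
For $0<t\le1$ put
\[
R(t)=t+t^{1+1/d},\qquad\lambda(t)=t(1+t^{1/d})^{-d}.
\]
Then $R'\ge1$, $\lambda'=\lambda/R$, $\lambda\le t\le R$, and $R/\lambda\to1$ as $t\to0$. For $|x|<R(t)$ define
\[
\omega=(R^2-|x|^2)^{-(d-1)/2},\qquad a=R\,\omega,\qquad b=x\,\omega .
\]
With $R=t$ this is the usual self-similar multiplier. A fixed shift of its vertex was used in \cite{ST}. Our shift grows with time.

Let $0<\alpha\le1/(8\Lambda)$ and $0<t_0<T\le1$ be small, let $\eps\in(0,1]$, $m>2/t_0$ and $L\in[\frac18,L_1]$. We modify $z_0$ on $B_{t_0}$ as follows. We set the velocity to zero, use Lemma \ref{lem:flat} to make $u_0$ equal to a constant $p$ on $B_{t_0/2}$, and replace this constant by $w_L(x/(\alpha\lambda(t_0)))$. With this datum at time $t_0$ we solve \eqref{app}, where $k_m(t)=m\lambda(\min\{t,T\})^{-2}$ and
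\[
H=-\eps\,\mathbf 1_{\{t\le T\}}J^*J(aV+b\cdot\nabla U),\qquad Jw=\kappa(x/\lambda(t))\,\nabla(\zeta_m*w).
\]
Now $\kappa\in C_c^\infty(B_{1/2})$ and $\kappa=1$ on $B_{1/4}$. Thus $H(t)$ is supported in $B_t$ and involves only values in $B_t$.

Let $\psi(t,x)=\psi_0(|x|-t)$, where $\psi_0$ is Lipschitz and non-increasing, equals $1$ on $(-\infty,0]$ and vanishes on $[\frac12t_0^{1+1/d},\infty)$. On the support of $\psi$, for $t_0\le t\le T$,
\begin{equation}\label{ab}
ct^{2-d}\le a-|b|\le a\le Ct^{3/2-d}.
\end{equation}

\begin{lemma}\label{lem:mono}
Let $\mathcal H(t)=\int\psi\,(a\e+b\cdot\p)$. For $t_0\le t\le T$,
\begin{equation}\label{mono}
\mathcal H(t)+\eps\int_{t_0}^t\|J(aV+b\cdot\nabla U)\|_{L^2}^2\le(1+C\alpha\Lambda)\,\alpha^{d-2}\int\e(w_L)+Ct^{3/2},
\end{equation}
where $C$ does not depend on $\alpha$, $t_0$, $T$, $\eps$, $m$ or $L$.
\end{lemma}

\begin{proof}
We apply \eqref{bal} to $(\psi a,\psi b)$. The term $H$ produces the second term on the left of \eqref{mono}.

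Put $\varpi=R^2-|x|^2$ and note that $Rk_m'=-2k_m$. The other terms in which $\psi$ is not differentiated add up to $\psi\omega$ times
\[
R'\Big[\e-\frac{(d-1)R}\varpi(R\e+x\cdot\p)\Big]-\frac{d-1}\varpi\big(Rx\cdot\p+\T(x,x)\big)-\operatorname{tr}\T-2k_mF .
\]
The square bracket is at most $\e\,\big(1-\frac{(d-1)R}{R+|x|}\big)$, which is non-positive because $d\ge3$. So we get an upper bound by replacing $R'$ by $1$. Since
\[
R^2\e+2Rx\cdot\p+\T(x,x)=\varpi(\e-|V|^2)+|RV+x\cdot\nabla U|^2
\]
and $\operatorname{tr}\T=|\nabla U|^2+d(|V|^2-\e)$, this upper bound equals
\[
2\e-|\nabla U|^2-|V|^2-2k_mF-\frac{d-1}\varpi|RV+x\cdot\nabla U|^2=-\frac{d-1}\varpi|RV+x\cdot\nabla U|^2\le0 .
\]

Next, $\partial_t\psi=-\partial_r\psi\ge0$, and $\T_{rr}\le\e$. By \eqref{ab}, the terms in which $\psi$ is differentiated add up to
\[
\partial_t\psi\,\big[a(\e+\p_r)+|b|(\p_r+\T_{rr})\big]\le Ct^{3/2-d}\,\partial_t\psi\,(\e+\p_r).
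\]
To bound this flux, use \eqref{bal} with the multiplier $((1-\psi)\chi(|x|+t),0)$, where $\chi$ decreases from $1$ to $0$ on $[3s,4s]$. It vanishes on the support of $H$ and on the set where the datum was modified. By \eqref{leb},
\[
\int_{t_0}^s\!\int\partial_t\psi\,(\e+\p_r)\le\int_{B_{4s}}\e(z_0)\le Cs^d .
\]
Summing over dyadic time intervals, we see that the flux contributes at most $Ct^{3/2}$.

It remains to estimate $\mathcal H(t_0)$. On the ball $|x|\le\alpha\Lambda\lambda(t_0)$ we have $\p=0$ and $a\le(1+C\alpha\Lambda)\lambda(t_0)^{2-d}$. This gives the first term on the right of \eqref{mono}. The rest of the support of $\psi(t_0)$ carries energy at most $Ct_0^d$, by \eqref{leb} and Lemma \ref{lem:flat}. By \eqref{ab} it contributes at most $Ct_0^{3/2}$.
\end{proof}

\subsection{Choice of the length}
Let
\[
\tilde\e(y)=(\alpha\lambda(T))^2\,\e(T,\alpha\lambda(T)y),\qquad\mathcal E_m(L)=\int_B\tilde\e,\qquad I_m(L)=\int_B\chi_L\tilde\e .
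\]
For $|x|\le\alpha\Lambda\lambda$ we have $a-|b|\ge(1-\alpha\Lambda)R^{2-d}$. By \eqref{mono} we can therefore fix first $\alpha$, and then $T_0$, so that for all $T\le T_0$ and all $t_0$, $\eps$, $m$ and $L$,
\begin{equation}\label{upper}
\mathcal E_m(L)\le\int\e(w_L)+\eta .
\end{equation}
The function $I_m$ is continuous on $[\frac18,L_1]$. Hence there is $L_m$ for which one of the following holds:
\begin{itemize}
\item[(A)] $L_m=\frac18$ and $I_m(L_m)\ge\theta$;
\item[(B)] $I_m(L_m)=\theta$;
\item[(C)] $L_m=L_1$ and $I_m(L_m)\le\theta$.
\end{itemize}
Let $U_m$ be the solution with $L=L_m$, and put
\[
D_T(U)=\inf_{q\in M}\|U(T,\alpha\lambda(T)\,\cdot)-q\|_{L^2(B)} .
\]

\begin{lemma}\label{lem:fat}
For fixed $T\le T_0$, $t_0$ and $\eps$, we have $D_T(U_m)>\eta'$ for infinitely many $m$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the same alternative holds and $L_m\to L$, $\mathcal E_m(L_m)\to\mathcal E$, $I_m(L_m)\to I$. By \eqref{ab} and \eqref{mono}, we may also assume that the maps $U_m(t,\alpha\lambda(t)y)$ converge in $C([t_0,T];L^2(B))$ to an $M$-valued map $\tilde u\in L^\infty((t_0,T);H^1(B))$.

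Since $\lambda'=\lambda/R$, the time derivative of $U_m(t,\alpha\lambda(t)y)$ is the value of $a^{-1}(aV_m+b\cdot\nabla U_m)$ at the same point. The viscous term in \eqref{mono} thus shows that $\partial_t\tilde u\in L^2((t_0,T);H^1(B))$. As $\tilde u(t_0)=w_L$, the map $u=\tilde u(T)$ satisfies $u\approx w_L$ on $B$. By lower semicontinuity and \eqref{upper},
\[
\int_B\chi_L\e(u)\le I,\qquad\int_B(1-s\chi_L)\e(u)\le\mathcal E-sI\quad(0\le s\le1),\qquad\mathcal E\le\int\e(w_L)+\eta\le K .
\]
Suppose that $\inf_q\|u-q\|_{L^2(B)}\le\eta'$. In case (A), Lemma \ref{lem:trap}(a) gives $\mathcal E\ge E_L+\theta$. In case (B), Lemma \ref{lem:trap}(b) gives $\mathcal E\ge E_L+\theta^2-\eta$. In case (C), it gives $\mathcal E\ge E_{L_1}-\eta$. Each of these bounds contradicts \eqref{gap}. So $\lim D_T(U_m)>\eta'$ along the subsequence.
\end{proof}

\subsection{Conclusion}
Let $\rho=\chi(|x-x_1|+t)$, where $\chi$ is Lipschitz and non-increasing, takes values in $[0,1]$ and is eventually zero. By \eqref{bal}, $\int(1-\psi)\rho\,\e$ does not increase on $[t_0,T]$, and $\int\rho\,\e$ does not increase after time $T$. By \eqref{ab} and \eqref{mono}, $\int\psi\,\e\le Ct^{d-2}$ on $[t_0,T]$. Hence
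\begin{equation}\label{fin}
\int\rho(t)\e(t)\le\int\rho(0)\e(z_0)+C\min\{t,T\}^{d-2},\qquad t\ge t_0 .
\end{equation}
By \eqref{mono} and \eqref{fin}, the second quantity in \eqref{comp} is $O(\sqrt\eps)$, uniformly in $t_0$ and $m$.

Fix $T\le T_0$. For large $j$ take $t_0=\eps=1/j$, and use Lemma \ref{lem:fat} to choose $m_j>2j$ with $D_T(U_{m_j})>\eta'$. The modified data converge to $z_0$ in $\Hl$, since their energy on $B_{t_0}$ is $O(t_0^{d-2})$. After shifting time by $t_0$ we can apply Proposition \ref{prop:comp}. We obtain a weak solution $z^T=(u^T,v^T)$ with the datum $z_0$ such that
\begin{equation}\label{last}
D_T(u^T)\ge\eta',\qquad\int_{B(x,s-t)}\e(z^T(t))\le\int_{B(x,s)}\e(z_0)+C\min\{t,T\}^{d-2}
\end{equation}
for all $x$ and all $0\le t<s$. The constant $C$ does not depend on $T$.

If $T<T'\le T_0$, then the Poincar\'e inequality, \eqref{leb} and \eqref{last} give
\[
D_{T'}(u^T)^2\le C\big(T'^2+(T/T')^{d-2}\big).
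\]
So we can choose $T_1>T_2>\dots$, with $T_1$ as small as we please, such that
\[
D_{T_i}(u^{T_j})<\eta'\le D_{T_i}(u^{T_i}),\qquad i<j .
\]
The solutions $z^{T_j}$ are then pairwise different on $[0,T_1]$. If $T_1\le\gamma$ and $CT_1^{d-2}\le\gamma$, they satisfy \eqref{almost}. This proves Theorem \ref{thm1}.\qed

\begin{thebibliography}{99}

\bibitem{BCGS} F. Bethuel, J.-M. Coron, J.-M. Ghidaglia and A. Soyeur, \emph{Heat flows and relaxed energies for harmonic maps}, in: Nonlinear diffusion equations and their equilibrium states 3, Birkh\"auser, 1992.

\bibitem{BC} H. Brezis and J.-M. Coron, \emph{Large solutions for harmonic maps in two dimensions}, Comm. Math. Phys. 92 (1983).

\bibitem{BCL} H. Brezis, J.-M. Coron and E. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986).

\bibitem{BN} H. Brezis and L. Nirenberg, \emph{Degree theory and BMO. I}, Selecta Math. (N.S.) 1 (1995).

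\bibitem{BO1} Z. Brze\'zniak and M. Ondrej\'at, \emph{Strong solutions to stochastic wave equations with values in Riemannian manifolds}, J. Funct. Anal. 253 (2007).

\bibitem{BO} Z. Brze\'zniak and M. Ondrej\'at, \emph{Stochastic geometric wave equations with values in compact Riemannian homogeneous spaces}, Ann. Probab. 41 (2013). Numbering as in the 2011 preprint arXiv:1101.4835.

\bibitem{CST} T. Cazenave, J. Shatah and A. S. Tahvildar-Zadeh, \emph{Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang--Mills fields}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 68 (1998).

\bibitem{Co} J.-M. Coron, \emph{Nonuniqueness for the heat flow of harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

\bibitem{DGT} A. Debussche, N. Glatt-Holtz and R. Temam, \emph{Local martingale and pathwise solutions for an abstract fluids model}, Phys. D 240 (2011).

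\bibitem{Fr} A. Freire, \emph{Global weak solutions of the wave map system to compact homogeneous spaces}, Manuscripta Math. 91 (1996).

\bibitem{Ge} P. Germain, \emph{Besov spaces and self-similar solutions for the wave-map equation}, Comm. Partial Differential Equations 33 (2008).

\bibitem{LW} L. H. Loomis and H. Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. 55 (1949).

\bibitem{Lu} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. 37 (1988).

\bibitem{MY} W. H. Meeks and S.-T. Yau, \emph{Topology of three dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. 112 (1980).

\bibitem{MS} S. M\"uller and M. Struwe, \emph{Global existence of wave maps in $1+2$ dimensions with finite energy data}, Topol. Methods Nonlinear Anal. 7 (1996).

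\bibitem{QZ} P. Qu and M. Zhang, \emph{Sharp non-uniqueness of weak solutions to the semilinear wave equation}, arXiv:2609.15442.

\bibitem{Ri} T. Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. 175 (1995).

\bibitem{SaU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981).

\bibitem{Sc} V. Scheffer, \emph{An inviscid flow with compact support in space-time}, J. Geom. Anal. 3 (1993).

\bibitem{SU} R. Schoen and K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983).

\bibitem{Sh} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988).

\bibitem{STZ} J. Shatah and A. S. Tahvildar-Zadeh, \emph{On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. 47 (1994).

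\bibitem{Si} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.

\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010).

\bibitem{St} M. Struwe, \emph{Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality}, Comm. Pure Appl. Math. 52 (1999).

\bibitem{Wi} K. Widmayer, \emph{Non-uniqueness of weak solutions to the wave map problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), arXiv:1310.4419.

\bibitem{Zh1} Y. Zhou, \emph{Uniqueness of weak solutions of $1+1$ dimensional wave maps}, Math. Z. 232 (1999).

\bibitem{Zh2} Y. Zhou, \emph{Global weak solutions for $1+2$ dimensional wave maps into homogeneous spaces}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999).

\bibitem{Zi} D. Ziener, \emph{Nonconstant weakly harmonic maps with constant trace}, arXiv:2609.14760.

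\end{thebibliography}

\end{document}
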